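\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{cite}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\CC}{\mathfrak{C}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
\textbf{\LARGE Surface order parameter of the chiral Potts model from cyclic representations of the 6-vertex reflection algebra}

\vspace{25pt}
Claude. Autonomous unpublished manuscript
\vspace{25pt}
\end{center}

\begin{itemize}
\item[ ] \textbf{Abstract.} We compute the spontaneous magnetization at a free boundary of the solvable $N$-state chiral Potts model. We consider a family of positive Boltzmann weights, parametrized by two angles $0<v<u<\pi/2N$, whose transfer matrix with free boundaries commutes with Sklyanin's transfer matrix for the Bazhanov-Stroganov Lax operator. For a spin $\sigma$ on the boundary of the half-plane we obtain
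\[
\langle \ee^{2\pi\ii\sigma/N}\rangle=\frac{\sin v}{\sin u}\left(\frac{\sin Nv}{\sin Nu}\right)^{(N-2)/N^2}.
\]
The formula is proven, without any analyticity assumption, for every $N$ and $u$ on an interval of low temperatures. It therefore sums the low temperature expansion to all orders. For $N=2$ it is the formula of McCoy and Wu. Its continuation to the critical point has the surface exponent $(N-1)(N+2)/2N^2$, which for $N=3$ is Cardy's value $5/9$. The proof rests on a functional equation that expresses how the boundary reflects a half-line of spin $1/2$ into a half-line of spin $(N-1)/2$.
\end{itemize}

\newpage\tableofcontents\newpage

\section{Introduction}

Integrable models with boundaries are among the few interacting systems in which surface effects can be computed exactly. Their algebraic framework is the reflection equation of Cherednik and Sklyanin \cite{Che,Skl}. Solving such a model has two stages: finding the spectrum of the transfer matrix, and then finding the expectation values of local operators in the thermodynamic limit.

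For the cyclic representations of the 6-vertex reflection algebra, the first stage was carried out by Maillet, Niccoli and Pezelier by separation of variables \cite{MNP1,MNP2}, with the second stage as a stated motivation. They also asked which solvable models of non 6-vertex type are attached to these representations. For periodic chains the answer is the chiral Potts model \cite{BPA,BS,BBP}.

In this paper we attach to these representations a chiral Potts model with a free boundary, and we compute its surface order parameter. Let $N\geq2$, $\omega=\ee^{2\pi\ii/N}$ and
\begin{equation}\label{param}
0<v<u<\frac{\pi}{2N},\qquad k=\frac{\sin Nv}{\sin Nu},\qquad
\gamma=\left(\frac{\sin N(u-v)}{\sin N(u+v)}\right)^{1/N}.
\end{equation}
Spins $\sigma(i,l)\in\mathbb{Z}_N$ sit on the half-plane $i\geq1$, $l\in\mathbb{Z}$. A configuration has the weight
\begin{equation}\label{model}
\prod_{i\geq1,\;l}W\big(\sigma(i,l)-\sigma(i+1,l)\big)\,\Wb\big(\sigma(i,l+1)-\sigma(i,l)\big),
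\end{equation}
where $W$ and $\Wb$ are the positive $N$-periodic functions
\begin{equation}\label{weights}
W(n)=\prod_{j=1}^{n}\frac{\sin\big(\frac{(2j-1)\pi}{2N}-u\big)}{\sin\big(\frac{(2j-1)\pi}{2N}+u\big)},\qquad
\Wb(n)=\gamma^n\prod_{j=1}^{n}\frac{\sin\big(\frac{(j-1)\pi}{N}+u+v\big)}{\sin\big(\frac{j\pi}{N}-u+v\big)}.
\end{equation}
This is the solvable chiral Potts model of modulus $k$, with the chirality directed along the boundary. Zero temperature is $v=u$, and $v=0$ is the critical model of Fateev and Zamolodchikov \cite{FZ}. We set to $0$ all spins outside the rectangle $i\leq L$, $|l|\leq L$, and define
\begin{equation}\label{defM}
\M=\lim_{L\to\infty}\big\langle\omega^{\sigma(1,0)}\big\rangle_L .
\end{equation}
Our main result, Theorem \ref{main}, states that for every $N$ and $u$ there is $v_0<u$ such that
\begin{equation}\label{formula}
\M=\frac{\sin v}{\sin u}\;k^{(N-2)/N^2}\qquad\text{for }v_0<v<u .
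\end{equation}
The right hand side is analytic on the whole interval $0<v<u$. We expect it to equal $\M$ there, but we do not prove this. Our statements on critical exponents refer to this analytic continuation.

Let us recall what is known about such order parameters. In the bulk, the formula $\langle\omega^{j\sigma}\rangle=k^{j(N-j)/N^2}$ was conjectured by Albertini, McCoy, Perk and Tang \cite{AMPT}. For $N\geq3$ the rapidities lie on a curve of higher genus and the corner transfer matrix method fails. The conjecture stood for sixteen years, until Baxter \cite{Bax05} derived it, under an analyticity assumption, from the broken rapidity lines of Jimbo, Miwa and Nakayashiki \cite{JMN}. Algebraic derivations in the superintegrable case followed \cite{ISTPG,AYP}.

At a boundary, the Ising magnetization was found by McCoy and Wu \cite{MW}. It was later rederived by reflecting half-lines \cite{DP}, a method developed for the 6-vertex and 8-vertex models \cite{JKKKM,JKKMW} and extended to Belavin's model \cite{Qua}. These computations use the dependence of the weights on differences of rapidities, which the chiral Potts model lacks. For the latter model, Baxter obtained surface free energies in the superintegrable case \cite{Bax89}. Zhou \cite{Zho} treated boundary star-triangle relations for non-chiral $\mathbb{Z}_N$ models, and remarked that fixed boundary spins are integrable in the chiral case too. Open systems are also one of the aims of Weston's recent work on cyclic representations \cite{Wes}. We know of no previous formula, derived or conjectured, for \eqref{defM} when $N\geq3$.

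Our proof takes two ideas from \cite{Bax05}. One is to relate the rapidities of the two halves of a broken line so that they fuse into a line whose weights are polynomial in one variable $t$. The other is to compare $t=0$ with $t=\infty$ by a Wiener-Hopf factorization. The new ingredient is that the boundary exchanges the fused half-lines of dimensions $2$ and $N$. Their expectation values are analytic on complementary regions of the $t$-sphere, and the mismatch between them produces the exponent $N-2$ in \eqref{formula}. The analyticity that we need is proven by a convergent contour expansion. The only results used without proof are the star-triangle relation \cite{BPA} and the Koteck\'y-Preiss theorem \cite{KP}.

The plan is the following. Section 2 recalls the chiral Potts weights and derives the fusion identities that we use. Section 3 introduces the free boundary, relates it to the reflection algebra and proves two exact identities on finite lattices. Section 4 deals with the thermodynamic limit. Section 5 derives and solves the functional equation. The appendix contains the convergence proof, the reduction to the Ising model and a direct check for $N=3$.

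\section{Chiral Potts weights and cyclic representations of the 6-vertex Yang-Baxter algebra}

In this section we write the chiral Potts weights as operators and relate them to the Bazhanov-Stroganov monodromy matrix. The lemmas are versions of results of \cite{BS,BBP}. We give the short proofs because the factors at the ends of the lines matter later.

\subsection{Boltzmann weights and star-triangle relation}

Let $0<k,k'<1$ with $k^2+k'^2=1$. A rapidity is a quadruple $p=(a_p,b_p,c_p,d_p)$ of nonzero complex numbers such that $a_p^N+k'b_p^N=kd_p^N$ and $k'a_p^N+b_p^N=kc_p^N$. In terms of $x_p=a_p/d_p$, $y_p=b_p/c_p$ and $\mu_p=d_p/c_p$ these equations read
\begin{equation}\label{curve}
kx_p^N=1-k'\mu_p^{-N},\qquad ky_p^N=1-k'\mu_p^N .
\end{equation}
We also put $t_p=x_py_p$. The weights
\begin{equation}\label{CP}
W_{pq}(n)=\prod_{j=1}^n\frac{d_pb_q-a_pc_q\omega^j}{b_pd_q-c_pa_q\omega^j},\qquad
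\Wb_{pq}(n)=\prod_{j=1}^n\frac{\omega a_pd_q-d_pa_q\omega^j}{c_pb_q-b_pc_q\omega^j}
\end{equation}
are $N$-periodic and satisfy the star-triangle relation \cite{BPA}
\begin{equation}\label{ST}
\sum_{\sigma}\Wb_{pq}(\sigma_1-\sigma)W_{pr}(\sigma-\sigma_2)\Wb_{qr}(\sigma-\sigma_3)
=\varrho_{pqr}\,W_{qr}(\sigma_1-\sigma_2)\Wb_{pr}(\sigma_1-\sigma_3)W_{pq}(\sigma_3-\sigma_2),
\end{equation}
where $\varrho_{pqr}$ does not depend on the spins.

On $(\mathbb{C}^N)^{\otimes L}$, let $Z_i$ and $X_i$ act in the $i$-th factor by $Z|\sigma\rangle=\omega^\sigma|\sigma\rangle$ and $X|\sigma\rangle=|\sigma+1\rangle$. We put $Z_0=Z_{L+1}=1$ and
\begin{equation}
h_{2i-1}=X_i\quad(1\leq i\leq L),\qquad h_{2i}=Z_iZ_{i+1}^{-1}\quad(0\leq i\leq L).
\end{equation}
Then $h_i^N=1$ and $h_{i+1}h_i=\omega h_ih_{i+1}$, while all other pairs commute. The operator $h_0=Z_1^{-1}$ measures the boundary spin. For $1\leq i\leq 2L$ we define $R_i(p,q)=f_{pq}(h_i)$, where
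\begin{equation}
f_{pq}(h)=\sum_{n=0}^{N-1}\Wb_{pq}(n)h^n\quad(i\text{ odd}),\qquad f_{pq}(\omega^n)=W_{pq}(n)\quad(i\text{ even}).
\end{equation}
To treat both parities together, write $(g_p,g'_p)=(d_p,c_p)$ for odd $i$ and $(g_p,g'_p)=(c_p,d_p)$ for even $i$. Then
\begin{equation}\label{rec}
(b_pg'_q-g_pa_qh)\,f_{pq}(h)=(g'_pb_q-a_pg_qh)\,f_{pq}(h/\omega)\qquad(h^N=1).
\end{equation}
For even $i$ this is the definition of $W_{pq}$. For odd $i$, multiply the recursion between $\Wb_{pq}(n)$ and $\Wb_{pq}(n-1)$ by $(h/\omega)^n$ and sum over $n$.

We only use pairs of rapidities for which the weights are finite, $f_{pq}\neq0$, and the linear factors in \eqref{rec} do not vanish. This is checked for our rapidities in Section \ref{limits}. The $R_i$ are then invertible, and \eqref{rec} determines them up to a scalar. We write $\propto$ for equality up to a nonzero scalar. We have $R_i(p,q)R_i(q,p)\propto1$ by \eqref{rec}, and
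\begin{equation}\label{YB}
R_i(p,q)R_{i+1}(p,r)R_i(q,r)\propto R_{i+1}(q,r)R_i(p,r)R_{i+1}(p,q).
\end{equation}
For odd $i$ this is \eqref{ST}, and for even $i$ it is \eqref{ST} with all spins negated.

\subsection{Monodromy matrix and fused half-lines}

For a list of rapidities $\rr=(r_1,\dots,r_{2L})$ we define
\begin{equation}\label{mono}
Y(t|\rr)=H_0P_1(r_1|t)H_1\cdots P_{2L}(r_{2L}|t)H_{2L},\qquad
P_i(p|t)=\begin{pmatrix}b_p&-tg_p\\ g'_p&-\omega a_p\end{pmatrix},
\end{equation}
where $H_i=\diag(1,h_i)$. Grouping the factors by sites writes $Y$ as the product of the matrices $\diag(1,Z_i^{-1})P_{2i-1}\diag(1,X_i)P_{2i}\diag(1,Z_i)$. These are Bazhanov-Stroganov Lax operators, in the gauge of the $\tau_2$-model.

\begin{lemma}\label{RLL}
If the displayed rapidities occupy the positions $i$ and $i+1$, then
\[
R_i(p,q)\,Y(t|\dots,q,p,\dots)=Y(t|\dots,p,q,\dots)\,R_i(p,q).
\]
\end{lemma}

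\begin{proof}
The operator $R_i$ commutes with all factors of \eqref{mono} except $H_{i\pm1}$. Put
\[
\Lambda^{qp}(h)=P_i(q|t)\diag(1,h)P_{i+1}(p|t)=
\begin{pmatrix}b_qb_p-tg_qg_ph&-t(b_qg'_p-\omega g_qa_ph)\\ g'_qb_p-\omega a_qg_ph&\omega^2a_qa_ph-tg'_qg'_p\end{pmatrix}.
\]
The claim reduces to $f_{pq}(\omega^jh)\Lambda^{qp}_{jn}(h)=f_{pq}(\omega^nh)\Lambda^{pq}_{jn}(h)$ for $j,n\in\{0,1\}$. The diagonal entries are symmetric in $p$ and $q$. Both off-diagonal equations are \eqref{rec} at the point $\omega h$.
\end{proof}

A half-line of rapidity $p$ is the operator
\begin{equation}
\Phi(p|\rr)=R_1(p,r_1)R_2(p,r_2)\cdots R_{2L}(p,r_{2L}).
\end{equation}
For $1\leq m\leq N-1$ and $0\leq j\leq m$ we define polynomials in $t$ by
\begin{equation}\label{Pm}
\sum_{n=0}^mP_i^{(m)}(r|t)_{jn}\,\eta^n=\prod_{l=1}^{j}(g'_r-\omega^la_r\eta)\prod_{l=0}^{m-j-1}(b_r-\omega^{-l}tg_r\eta).
\end{equation}
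The fused half-line of spin $m/2$ has the components
\begin{equation}\label{Ym}
Y^{(m)}_j(t,\zeta|\rr)=\sum_{n_1,\dots,n_{2L}=0}^m\zeta^{n_{2L}}\prod_{i=1}^{2L}P^{(m)}_i(r_i|t)_{n_{i-1}n_i}\;h_0^{n_0}h_1^{n_1}\cdots h_{2L}^{n_{2L}},\qquad n_0=j .
\end{equation}
For $m=1$ these are the two components of $Y(t|\rr)\binom{1}{\zeta}$. Finally, let $Vp=(a_p/\omega,b_p,c_p,d_p)$.

\begin{lemma}\label{fusion}
For $0\leq j\leq m$, with a scalar that does not depend on $j$,
\[
\Phi(V^mp|\rr)^{-1}\,h_0^j\,\Phi(p|\rr)\propto y_p^{\,j}\;Y_j^{(m)}(t_p,1/y_p|\rr).
\]
\end{lemma}

\begin{proof}
Let $q=V^mp$ and $r=r_i$. We have $R_i(q,r)^{-1}h_{i-1}^jR_i(p,r)=h_{i-1}^jF_j(h_i)$, where $F_j(h)=f_{pr}(h)/f_{qr}(\omega^jh)$. By \eqref{rec},
\[
\frac{F_0(h)}{F_0(h/\omega)}=\frac{g'_pb_r-a_pg_rh}{g'_pb_r-\omega^{-m}a_pg_rh},\qquad
\frac{F_j(h)}{F_{j-1}(h)}=\frac{b_pg'_r-\omega^jg_pa_rh}{g'_pb_r-\omega^{j-m}a_pg_rh}.
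\]
Hence, with a constant $C\neq0$ independent of $j$,
\[
F_j(h)=C\prod_{l=1}^j(b_pg'_r-\omega^lg_pa_rh)\prod_{l=0}^{m-j-1}(g'_pb_r-\omega^{-l}a_pg_rh).
\]
Put $\eta_i=g_ph_i/b_p$. Because the parity changes, $\eta_{i-1}=g'_ph_{i-1}/b_p$. Using $t_p=a_pb_p/g_pg'_p$ we obtain
\[
R_i(q,r)^{-1}\eta_{i-1}^jR_i(p,r)=C(g'_p)^m\,h_{i-1}^j\sum_{n=0}^mP_i^{(m)}(r|t_p)_{jn}\,\eta_i^n .
\]
We apply this for $i=1,\dots,2L$ in turn, noting that $h_{i-1}$ commutes with $R_{i+1},\dots,R_{2L}$. The lemma follows from $\eta_0=h_0/y_p$ and $\eta_{2L}=h_{2L}/y_p$.
\end{proof}

\begin{lemma}\label{gauge}
If $\tilde p=(\omega a_p,b_p,c_p,\omega d_p)$, then $\Phi(\tilde p|\rr)\propto h_0^{-1}\Phi(p|\rr)$.
\end{lemma}

\begin{proof}
By \eqref{rec}, $R_{2i-1}(\tilde p,r)\propto Z_iR_{2i-1}(p,r)Z_i^{-1}$ and $R_{2i}(\tilde p,r)\propto Z_iR_{2i}(p,r)Z_{i+1}^{-1}$. The product telescopes, and $Z_{L+1}=1$.
\end{proof}

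\section{Free boundary and cyclic representations of the 6-vertex reflection algebra}

In this section we identify \eqref{weights} as the chiral Potts weights of a rapidity and its mirror image. We then prove the identities on finite lattices on which the computation rests.

\subsection{Reflection of rapidities and boundary transfer matrix}

Let $s=\ee^{\ii\pi/N}$. The map
\begin{equation}\label{star}
p\mapsto p^*=(d_p/s,\;c_p,\;b_p,\;sa_p)
\end{equation}
is an involution of the curve, with $y_{p^*}=1/y_p$ and $t_{p^*}=1/(\omega t_p)$. It is the product of the automorphisms $S$ and $R$ of \cite{BPA,Bax05}. For odd $i$, both linear factors in \eqref{rec} are unchanged under $(p,q)\mapsto(q^*,p^*)$. Therefore
\begin{equation}\label{refl}
R_1(q^*,p^*)\propto R_1(p,q).
\end{equation}

From now on $k$ and $\gamma$ are given by \eqref{param}, and $r$ is the particular rapidity
\begin{equation}\label{r}
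r=\big(\gamma^{1/2}\ee^{-\ii u}/s,\;\ee^{\ii(v-u)},\;1,\;\gamma^{1/2}\ee^{\ii v}\big).
\end{equation}
It satisfies \eqref{curve}, because $k'\mu_r^{\pm N}=\ee^{\pm\ii Nv}\sin N(u\mp v)/\sin Nu$ and
\[
\sin Nu=\ee^{\pm\ii Nv}\sin N(u\mp v)\pm\ee^{-\ii N(u\mp v)}\sin Nv .
\]
For the pair $(r,r^*)$, the $j$-th factors of the two products in \eqref{CP} are
\[
\frac{1-s^{2j-1}\ee^{-2\ii u}}{\ee^{-2\ii u}-s^{2j-1}}\qquad\text{and}\qquad
\gamma\,\frac{s\,\ee^{-2\ii u}-s^{2j-1}\ee^{2\ii v}}{1-s^{2j}\ee^{2\ii(v-u)}} .
\]
So $W_{rr^*}=W$ and $\Wb_{rr^*}=\Wb$ are the weights \eqref{weights}. We abbreviate $R_i=R_i(r,r^*)$.

The model \eqref{model} on a strip of width $L$ with two free boundaries has the row transfer matrix
\[
\mathsf{T}^{\rm chP}=(R_2R_4\cdots R_{2L-2})(R_1R_3\cdots R_{2L-1}).
\]
Let $\hat P_i$ be the adjugate matrix of $P_i$, and let $\hat Y=H_{2L}^{-1}\hat P_{2L}\cdots H_1^{-1}\hat P_1H_0^{-1}$. Then
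\begin{equation}
\mathcal{T}(t|\rr)=\tr\big\{K(t)^{-1}\,\hat Y(\omega/t|\rr)\,K(t)\,Y(t|\rr)\big\},\qquad K(t)=\diag(1,-t/s),
\end{equation}
is, in our gauge, a boundary transfer matrix of the class studied in \cite{MNP1,MNP2}, with diagonal boundary matrices. The next proposition places our model in that setting. It is not needed for the proof of \eqref{formula}.

\begin{proposition}
The matrix $\mathsf{T}^{\rm chP}$ commutes with $\mathcal{T}(t|r^*,r,\dots,r^*,r)$ for all $t$.
\end{proposition}

\begin{proof}
The matrix $\hat Y$ is $Y^{-1}$ times a scalar which is symmetric in $r_1,\dots,r_{2L}$. Hence Lemma \ref{RLL} holds with $\mathcal{T}$ in place of $Y$.

The quantities $ad$, $bc$ and $cd+sab$ are invariant under \eqref{star}. The rapidity $r_1=(a,b,c,d)$ enters $\mathcal{T}$ only through
\[
\hat P_1(r_1|\omega/t)K(t)P_1(r_1|t)=\begin{pmatrix}-s(cd+sab)&\omega(t+s)ad\\-(1+t/s)bc&t(cd+sab)\end{pmatrix}.
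\]
After conjugation by $H_{2L}$, the rapidity $r_{2L}=(a,b,c,d)$ enters only through the numbers
\[
\sum_{n=0}^1\omega^{n(j-l)}(-s/t)^nP_{2L}(r_{2L}|t)_{ln}\,\hat P_{2L}(r_{2L}|\omega/t)_{nj}.
\]
They equal $-s(cd+sab)$ for $j=l=0$ and $\omega(cd+sab)/t$ for $j=l=1$, and they are multiples of $bc$ or $ad$ otherwise. So $\mathcal{T}$ is invariant under $r_1\mapsto r_1^*$ and under $r_{2L}\mapsto r_{2L}^*$.

The odd factors of $\mathsf{T}^{\rm chP}$ carry the list $(r^*,r,\dots,r^*,r)$ to $(r,r^*,\dots,r,r^*)$. Reflecting its two ends and applying the even factors restores the original list.
\end{proof}

\subsection{Reflection of half-lines}

We work on a triangle, because half-lines can be moved across it without producing boundary terms. Let $T_0=1$ and $T_n=R_n\cdots R_2R_1$, and let $|0\rangle$ be the state with all spins equal to $0$. For an operator $O$ and $0\leq n\leq 2L$ we put
\begin{equation}\label{bracket}
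[O]_n=\langle0|\,T_0T_1\cdots T_{n-1}\;O\;T_n\cdots T_{2L-1}\,|0\rangle .
\end{equation}
The number $[1]_n$ does not depend on $n$. It is the partition function of \eqref{model} on the triangle $i\leq l\leq 2L-1-i$, with all other spins equal to $0$. Inserting $h_0$ measures $\omega^{-\sigma(1,2L-n)}$.

When $O$ depends on a list of rapidities, it is evaluated in $[O]_n$ at
\[
\rr_n=(\underbrace{r,\dots,r}_{n},\underbrace{r^*,\dots,r^*}_{2L-n}).
\]
We also define
\begin{equation}\label{Kp}
\mathcal{K}(p)=R_1(r,p)R_1(r,p^*)=\mathcal{K}(p^*),\qquad T_n^{(p)}=R_n\cdots R_2\,\mathcal{K}(p).
\end{equation}

\begin{lemma}\label{unfold}
With a scalar that does not depend on $j$,
\begin{equation}\label{unfolded}
\big[\Phi(q)^{-1}h_0^j\,\Phi(p)\big]_n\propto
\langle0|\,\Phi(q|\rr_0)^{-1}\,T_1^{(q)}\cdots T_n^{(q)}\;h_0^j\;T_{n+1}^{(p)}\cdots T_{2L}^{(p)}\,\Phi(p|\rr_{2L})\,|0\rangle .
\end{equation}
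\end{lemma}

\begin{proof}
By \eqref{YB}, $\Phi(p|\dots,r,r^*,\dots)R_i\propto R_{i+1}\Phi(p|\dots,r^*,r,\dots)$, where the displayed rapidities occupy the positions $i$ and $i+1$. For $0\leq n\leq 2L-1$, we use this with $i=n,\dots,1$ and get
\[
\Phi(p|\rr_n)\,T_n\propto R_{n+1}\cdots R_2\;R_1(p,r^*)R_1(p,r)^{-1}\,\Phi(p|\rr_{n+1}).
\]
By \eqref{refl}, $R_1(p,r^*)R_1(p,r)^{-1}\propto\mathcal{K}(p)$. Hence $\Phi(p|\rr_n)T_n\propto T_{n+1}^{(p)}\Phi(p|\rr_{n+1})$. This relation moves $\Phi(p)$ to the right end of \eqref{bracket} and $\Phi(q)^{-1}$ to its left end.
\end{proof}

On the right hand side of \eqref{unfolded} the half-lines lie along the fixed sides of the triangle. Near the measured spin, $p$ and $q$ appear only in the boundary weights $\mathcal{K}(p)$ and $\mathcal{K}(q)$, which do not distinguish a rapidity from its reflection.

\subsection{Reconstruction of the boundary spin}

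We now express the boundary spin through the values at $t=0$ and $t=\infty$ of the operators $Y_j(t)=Y_j^{(1)}(t,1|\rr)$. The operators $A_\pm$ below are sums of lattice parafermions. Related conservation laws appear in \cite{Fen,IW}.

\begin{lemma}\label{edge}
The polynomials $Y_0(t)$ and $Y_1(t)$ have degree at most $L$. The constant term of $Y_0$ is the scalar $\prod_ib_{r_i}$, and the coefficient of $t^L$ in $Y_1$ is the scalar $(-1)^L\prod_ic_{r_i}$. The operators
\[
A_+=Y_0(0)^{-1}Y_1(0),\qquad A_-=\lim_{t\to\infty}Y_1(t)^{-1}Y_0(t)
\]
satisfy, for $1\leq n\leq 2L$,
\begin{equation}\label{Ward}
\ee^{\pm\ii v}[A_\pm]_n-\ee^{\mp\ii v}[A_\pm]_{n-1}=\pm2\ii\sin u\;[h_0^{\pm1}]_n .
\end{equation}
\end{lemma}

\begin{proof}
Write $r_1=(a,b,c,d)$. Separating the first factors of \eqref{mono} gives
\[
Y_0=bB_0-tdB_1,\qquad Y_1=h_0(cB_0-\omega aB_1),
\]
where $B_0$ and $B_1$ do not depend on $r_1$. In \eqref{Ym}, a factor $t$ occurs exactly at the steps $(n_{i-1},n_i)=(0,1)$. Thus $B_0(0)=\prod_{i\geq2}b_{r_i}$, $\deg B_1\leq L-1$ and $\deg B_0\leq L$. Only the alternating sequence contributes to the coefficient of $t^L$ in $B_0$, which is
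\[
(-1)^L\Big(\prod_{i\geq2}c_{r_i}\Big)h_2h_4\cdots h_{2L}=(-1)^L\Big(\prod_{i\geq2}c_{r_i}\Big)h_0^{-1}.
\]
This proves the first statements. It also shows that
\[
A_+=\frac{c}{b}\,h_0+\frac{a}{b}\,E_+,\qquad A_-=\frac{b}{c}\,h_0^{-1}+\frac{d}{c}\,E_-,
\]
with $E_\pm$ independent of $r_1$. We take $r_1=r$ and $r_1=r^*$, eliminate $E_\pm$ and use \eqref{r}:
\[
\ee^{\pm\ii v}A_\pm(r,r_2,\dots)-\ee^{\mp\ii v}A_\pm(r^*,r_2,\dots)=\pm2\ii\sin u\;h_0^{\pm1}.
\]
Now let $(r,r_2,\dots)=\rr_n$. The two scalars in the statement are symmetric in the rapidities, so Lemma \ref{RLL} applies to $A_\pm$. It gives $T_{n-1}A_\pm(r^*,r_2,\dots)=A_\pm(\rr_{n-1})T_{n-1}$, and \eqref{Ward} follows.
\end{proof}

\section{Thermodynamic limit}

In this section we show that, at low temperature, ratios of the quantities \eqref{bracket} converge, are analytic in $t$ and forget the weights far from the measured spin.

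\subsection{Partition functions on ladders}

A \emph{ladder} is a finite plane graph of the following kind. It has $L$ vertical paths, called columns, whose end vertices are frozen. A last column $L+1$ consists of a single frozen vertex. Horizontal edges join consecutive columns without crossing. They cut the $i$-th gap, between the columns $i$ and $i+1$, into \emph{cells}, the top and bottom ones included. We require each cell to be bordered by at most six edges.

A vertex $o$ of the first column, not frozen, is marked. A cell is within distance $\varkappa$ of $o$ if it is joined to $o$ by a chain of at most $\varkappa$ cells in which consecutive cells share a vertex.

Spins $\sigma\in\mathbb{Z}_N$ sit on the vertices and vanish on the frozen ones. Each edge $e$ has a complex weight $w_e$, a function of the spin difference $n_e$ along it. Each cell $f$ has a complex weight $w_f$, a function of the differences along its edges. Each weight equals $1$ when its arguments vanish. For an integer $j$ we consider
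\begin{equation}\label{Zladder}
\mathcal{Z}=\sum_\sigma\omega^{-j\sigma(o)}\prod_ew_e\prod_fw_f .
\end{equation}
We call $\mathcal{Z}$ \emph{admissible}, with constants $(\varepsilon,\theta,B)$, if:
\begin{itemize}
\item[(a)] $|w_e(n)|\leq\varepsilon$ for $n\neq0$ on every vertical edge;
\item[(b)] in each gap, $|w_e(n)|\leq\theta$ for $n\neq0$ on all but at most two horizontal edges, and $w_f\equiv1$ on all but at most one cell;
\item[(c)] the exceptional weights in (b) have modulus at most $B$.
\end{itemize}
An \emph{admissible pair} $(\mathcal{Z},\mathcal{Z}')$ consists of two admissible sums on the same ladder, which differ only in $j$ and in the weight of the vertical edge just below $o$.

\begin{proposition}\label{cluster}
Given $N$, $0<\theta<1$ and $B\geq1$, there are $\varepsilon>0$ and a sequence $\Delta_\varkappa\to0$ with the following properties.
\begin{itemize}
\item[\textsf{I)}] For every admissible pair, $\mathcal{Z}\neq0$ and $\mathcal{Z}'/\mathcal{Z}=\ee^{\ell}$ with $|\ell|<1$. If admissible weights depend holomorphically on a parameter, so does $\ell$.
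\item[\textsf{II)}] If two admissible pairs have the same integers $j$ and coincide on the cells within distance $\varkappa$ of $o$, their values of $\ell$ differ by at most $\Delta_\varkappa$.
\end{itemize}
\end{proposition}

The proof is given in Appendix \ref{appKP}.

\subsection{Limits of the half-line expectation values}\label{limits}

We fix $N$ and $u$ and put $\delta=k'^{1/N}$, so that $\delta\to0$ as $v\to u$. All estimates below are uniform in $L$. The weight $W$ does not depend on $v$. It is even, and its factors with $2j-1<N$ lie in $(0,1)$. So we may take
\[
\theta=\max_{n\neq0}W(n)<1 .
\]

A family of rapidities is called \emph{regular} if, uniformly as $\delta\to0$, we have $b,c=1+O(\delta)$, the ratios $|a|/\delta$ and $|d|/\delta$ are bounded above and below, and $|x^N-1|$ is bounded below. Regularity is preserved by $V$ and by $*$. The rapidity $r$ is regular, since $\gamma^{N/2}=k'\sin Nu/\sin N(u+v)$ and $x_r^N\to-\ee^{-2\ii Nu}\neq1$.

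For regular $p$ and $q$, formula \eqref{CP} gives
\begin{equation}\label{small}
\Wb_{pq}(n)=O(\delta^2)\quad(0<n<N),\qquad W_{pq}(n)^{\pm1}=O(1).
\end{equation}
Moreover, the linear factors in \eqref{rec} do not vanish for small $\delta$. So all identities of Sections 2 and 3 apply.

A product of operators $R_i(p,q)$ between $\langle0|$ and $|0\rangle$ is a sum of the form \eqref{Zladder}. Each $R_{2i-1}$ gives an edge of the $i$-th column, and each $R_{2i}$ gives a horizontal edge of the $i$-th gap. In \eqref{bracket} with $O=h_0^j$, and on the right of \eqref{unfolded}, every cell has at most four edges.

\begin{lemma}\label{limitM}
For small $\delta$ the limit \eqref{defM} exists, $\M>0$, and $\M=\lim_{L\to\infty}[h_0^{\pm1}]_L/[1]_L$ for both signs.
\end{lemma}

\begin{proof}
The rectangles and the triangles are ladders, and their weights are admissible by \eqref{small}. Within any fixed distance of the measured spin, both coincide with the half-plane when $L$ is large. By Proposition \ref{cluster} the limits exist and are the same for both shapes.

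Since $W$ is even, the map $\sigma(i,l)\mapsto-\sigma(i,-l)$ preserves the measure on a rectangle. So the two signs give the same real number $\M$. It is positive because $\M=\ee^\ell$ with $|\ell|\leq1$.
\end{proof}

\begin{lemma}\label{limitG}
For regular $p,q$ and small $\delta$, the limit
\[
G(q,p)=\lim_{L\to\infty}\frac{[\Phi(q)^{-1}h_0\,\Phi(p)]_L}{[\Phi(q)^{-1}\Phi(p)]_L}
\]
exists and satisfies $G(q,p)=G(q^*,p^*)$.
\end{lemma}

\begin{proof}
We use Lemma \ref{unfold} and replace each $R_i(q,r^*)^{-1}$ by $R_i(r^*,q)$. We divide $\mathcal{K}(p)$ and $\mathcal{K}(q)$ by their diagonal entries, which are $1+O(\delta^2)$. By \eqref{small}, all vertical weights are then $O(\delta^2)$ for $n\neq0$. In each gap exactly two horizontal edges come from the half-lines, and their weights are bounded. All the others have the weight $W$. So the sums with $j=0$ and $j=1$ form an admissible pair.

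Within a fixed distance of $o$, and for large $L$, this ladder is the half-plane with the boundary weights replaced by $\mathcal{K}(p)$ below $o$ and by $\mathcal{K}(q)$ above $o$. Proposition \ref{cluster} and \eqref{Kp} give both claims.
\end{proof}

Let $\Gamma$ be the circle $|t-1|=1/N$, oriented counterclockwise. The point $0$ and all $N$-th roots of unity other than $1$ lie outside $\Gamma$. We introduce
\[
\mathcal{D}=\{|t-1|\geq1/N\}\cup\{\infty\},\qquad \tilde{\mathcal{D}}=\{1/(\omega t):|t-1|\leq1/N\}.
\]

\begin{lemma}\label{limitY}
For small $\delta$ there are functions $\varphi$ and $\tilde\varphi$, holomorphic on neighbourhoods of $\mathcal{D}$ and $\tilde{\mathcal{D}}$ respectively, such that
\[
\ee^{\varphi(t)}=\lim_{L\to\infty}\frac{[Y^{(1)}_1(t,\zeta)]_n}{[Y^{(1)}_0(t,\zeta)]_n},\qquad
\ee^{\tilde\varphi(t)}=\lim_{L\to\infty}\frac{[Y^{(N-1)}_{N-1}(t,\zeta)]_n}{[Y^{(N-1)}_0(t,\zeta)]_n}.
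\]
Here $n=L$ or $n=L-1$ and $\zeta=1+O(\delta)$, and the limits do not depend on these choices.
\end{lemma}

\begin{proof}
In the first case put $m=1$ and $\tau=t-1$. In the second case put $m=N-1$ and $\tau=1$. On a small fixed neighbourhood of the domain in question, $|\tau|$ is comparable to $1+|t|$, and $t$ stays away from $1,\omega,\dots,\omega^{m-1}$. By \eqref{Pm},
\begin{equation}\label{Pest}
\big(P^{(m)}_{2i-1}\big)_{jn}=O(|\delta\tau|^n),\qquad \big(P^{(m)}_{2i}\big)_{nj}=O(|\tau|^{m-n}).
\end{equation}

Inserting \eqref{Ym} adds to the $i$-th column one vertical edge, with difference $n_{2i-1}$. The vertex $o$ is the upper end of the new edge in the first column. The new edges of the columns $i$ and $i+1$ border the same cell, which now has at most six edges. The sum over $n_{2i}$ gives a weight to this cell. We distribute the factors as follows.

The new edge of a column $i\geq2$ gets the weight $\delta^n$, and that of the first column gets
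\[
\tau^{-n}\big(P_1^{(m)}\big)_{jn}\big/\big(P_1^{(m)}\big)_{j0}=O(\delta^n).
\]
Here $0\leq n\leq m$, and the weights vanish for $m<n<N$. The number $(P_1^{(m)})_{j0}=c_r^jb_r^{m-j}$ is a nonzero constant, which we factor out. With $n=n_{2i-1}$ and $n'=n_{2i+1}$, the cell gets the weight
\[
\tau^{n}(\delta\tau)^{-n'}\sum_l\big(P^{(m)}_{2i}\big)_{nl}\big(P^{(m)}_{2i+1}\big)_{ln'}\,h^l\quad(i<L),\qquad
\tau^n\sum_l\big(P^{(m)}_{2L}\big)_{nl}(\zeta h)^l\quad(i=L).
\]
The number $h$ is the eigenvalue of $h_{2i}$, which is determined by the differences along the cell.

By \eqref{Pest} these cell weights are $O(|\tau|^m)$. When all differences vanish they equal
\[
\prod_{l=0}^{m-1}\big(b_{r_{2i}}b_{r_{2i+1}}-\omega^{-l}t\,c_{r_{2i}}c_{r_{2i+1}}\big)\quad(i<L),\qquad
\prod_{l=0}^{m-1}\big(b_{r_{2L}}-\omega^{-l}t\zeta c_{r_{2L}}\big)\quad(i=L).
\]
For small $\delta$ these products are comparable to $|\tau|^m$, and they do not depend on $j$. After division by them, the sums with $j=0$ and $j=m$ form an admissible pair, with constants independent of $t$. The weights are holomorphic in $t$, also at $t=\infty$.

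Within a fixed distance of $o$, and for large $L$, these ladders do not depend on $L$, $n$ or $\zeta$. By Proposition \ref{cluster} the logarithms of the ratios converge uniformly in $t$, which proves the lemma.
\end{proof}

\section{Functional equation characterizing the surface order parameter}

In this section we combine the fusion and the reflection of half-lines into one equation on $\Gamma$, and we solve it.

For $t$ near $\Gamma$ and small $\delta$, let $\lambda(t)$ be the small root of
\begin{equation}\label{lambda}
k^2t^N=(1-k'\lambda)(1-k'/\lambda).
\end{equation}
It is holomorphic near $\Gamma$, and
\begin{equation}\label{lambdaest}
\lambda(t)=\frac{k'}{1-t^N}+O(k'^3).
\end{equation}
We put
\begin{equation}
y(t)=\left(\frac{1-k'\lambda(t)}{k}\right)^{1/N}=1+O(k'^2),
\end{equation}
with the principal branch.

\begin{proposition}\label{FE}
For small $\delta$ and all $t\in\Gamma$,
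\begin{equation}\label{functional}
\ee^{\varphi(t)}\;\ee^{\tilde\varphi(1/(\omega t))}=y(t)^{N-2}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $\mu$ with $\mu^N=\lambda(t)$, write $y=y(t)$ and put $p=(t\mu/y,\,y,\,1,\,\mu)$. By \eqref{lambda} this is a rapidity, with $t_p=t$ and $y_p=y$. By \eqref{lambdaest} it is regular, uniformly in $t\in\Gamma$. Lemma \ref{fusion} with $m=1$ and Lemma \ref{limitY} give
\begin{equation}\label{side1}
G(Vp,p)=y\,\ee^{\varphi(t)}.
\end{equation}

We now reflect both rapidities. We have
\[
(Vp)^*=(d_p/s,\;c_p,\;b_p,\;sa_p/\omega),\qquad V^{N-1}p^*=(\omega d_p/s,\;c_p,\;b_p,\;sa_p).
\]
By Lemma \ref{gauge}, $\Phi((Vp)^*)^{-1}\propto\Phi(V^{N-1}p^*)^{-1}h_0^{-1}$. Since $h_0^{-1}=h_0^{N-1}$,
\[
G\big((Vp)^*,p^*\big)=\lim_{L\to\infty}\frac{[\Phi(V^{N-1}p^*)^{-1}\,\Phi(p^*)]_L}{[\Phi(V^{N-1}p^*)^{-1}h_0^{N-1}\,\Phi(p^*)]_L}.
\]
We apply Lemma \ref{fusion} with $m=N-1$, using $y_{p^*}=1/y$ and $t_{p^*}=1/(\omega t)\in\tilde{\mathcal{D}}$. This gives
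\begin{equation}\label{side2}
G\big((Vp)^*,p^*\big)=y^{N-1}\,\ee^{-\tilde\varphi(1/(\omega t))}.
\end{equation}
By Lemma \ref{limitG}, \eqref{side1} and \eqref{side2} are equal.
\end{proof}

\begin{theorem}\label{main}
For every $N\geq2$ and $0<u<\pi/2N$ there is $v_0\in(0,u)$ such that, for $v_0<v<u$, the surface order parameter \eqref{defM} exists and equals
\[
\M=\frac{\sin v}{\sin u}\left(\frac{\sin Nv}{\sin Nu}\right)^{(N-2)/N^2}.
\]
\end{theorem}

\begin{proof}
We choose $v_0$ so that Lemmas \ref{limitM} and \ref{limitY} and Proposition \ref{FE} apply. By Lemma \ref{limitY} at $t=0$ and $t=\infty$, we have, for both $n=L$ and $n=L-1$,
\[
\frac{[A_+]_n}{[1]_n}\to\ee^{\varphi(0)},\qquad\frac{[A_-]_n}{[1]_n}\to\ee^{-\varphi(\infty)}.
\]
We take $n=L$ in \eqref{Ward}, divide by $[1]_L=[1]_{L-1}$ and use Lemma \ref{limitM}. This gives
\begin{equation}\label{twoM}
\M=\frac{\sin v}{\sin u}\,\ee^{\varphi(0)},\qquad \M=\frac{\sin v}{\sin u}\,\ee^{-\varphi(\infty)}.
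\end{equation}

It remains to compute $\varphi(0)-\varphi(\infty)$. By \eqref{functional}, the continuous function
\[
\varphi(t)+\tilde\varphi\big(1/(\omega t)\big)-(N-2)\log y(t)
\]
is constant on $\Gamma$. We integrate it against $dt/(2\pi\ii t)$. The constant and the term with $\tilde\varphi$ give zero, because they are holomorphic inside $\Gamma$ and $0$ lies outside. The function $\varphi$ is holomorphic outside $\Gamma$, so the residues at $0$ and $\infty$ give
\begin{equation}\label{Cauchy}
\varphi(\infty)-\varphi(0)=\frac{N-2}{2\pi\ii}\oint_\Gamma\log y(t)\,\frac{dt}{t}.
\end{equation}

We take $\lambda$ as the integration variable. By \eqref{lambdaest}, the functions $\lambda/k'$ and $\lambda/k'-1$ are uniformly close on $\Gamma$ to $1/(1-t^N)$ and $t^N/(1-t^N)$. So the curve $\lambda(\Gamma)$ lies in the unit disc and has winding number $-1$ around both $0$ and $k'$. Differentiating the logarithm of \eqref{lambda}, we find
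\begin{align*}
\frac{1}{2\pi\ii}\oint_\Gamma\log y\,\frac{dt}{t}
&=\frac{1}{2\pi\ii N^2}\oint_{\lambda(\Gamma)}\log\frac{1-k'\lambda}{k}\left(\frac{1}{\lambda-k'}-\frac1\lambda-\frac{k'}{1-k'\lambda}\right)d\lambda\\
&=-\frac{\log(1-k'^2)}{N^2}.
\end{align*}
Thus $\ee^{\varphi(0)-\varphi(\infty)}=k^{2(N-2)/N^2}$. We multiply the two equations \eqref{twoM} and take the square root, using $\M>0$.
\end{proof}

\begin{corollary}
The surface order parameter extends analytically from $(v_0,u)$ to $(0,u)$. As $v\to0$ this extension is asymptotic to a positive multiple of $(1-k'^2)^{\beta_1}$, where
\begin{equation}
\beta_1=\frac{(N-1)(N+2)}{2N^2}.
\end{equation}
For $N=3$ and $v_0<v<u$, the boundary spin equals $0$ with probability $(1+2\M)/3$, and takes each other value with probability $(1-\M)/3$.
\end{corollary}

\begin{proof}
The ratio $\sin v/k$ has a positive limit as $v\to0$, and $1+(N-2)/N^2=2\beta_1$. The last statement is Fourier inversion on $\mathbb{Z}_3$.
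\end{proof}

With the usual convention $1-k'^2\sim T_c-T$, the corollary gives $\beta_1=1/2$ for $N=2$. For $N=3$ it gives $\beta_1=5/9$, the value predicted by Cardy for the three-state Potts model from conformal invariance \cite{Car}. For general $N$, the ratio of $\beta_1$ to the bulk exponent $(N-1)/2N^2$ is $N+2$. This is also the ratio of the dimension $(N-1)/N$ of the parafermionic current to the dimension $(N-1)/(N(N+2))$ of the spin field in the $\mathbb{Z}_N$ conformal field theory \cite{ZF}. In the limit $u\to0$ at fixed $k$, the right hand side of \eqref{formula} becomes the pure power $(1-k'^2)^{\beta_1}$.

\section{Conclusions}

We have obtained a closed formula for the surface order parameter of the chiral Potts model, for any number of states. The factor $\sin v/\sin u$ comes from a conservation law of the Yang-Baxter algebra. The factor $k^{(N-2)/N^2}$, which is absent in the Ising model, comes from the reflection of a spin $1/2$ half-line into a spin $(N-1)/2$ half-line.

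Low temperature was needed only to control the thermodynamic limit, since the identities of Sections 2 and 3 are algebraic. Formula \eqref{formula} therefore holds on every interval $(v_1,u)$ on which $\M$ exists and is real analytic. To reach the critical point it would suffice to prove this analyticity on $(0,u)$, which we have not done. Two other problems remain open. One is the computation of $\langle\omega^{j\sigma}\rangle$ at the boundary for $2\leq j\leq N-2$. The other is the extension to the non-diagonal boundary matrices of \cite{MNP1,MNP2}.

\appendix

\section{Appendix}

\subsection{Proof of convergence of the contour expansion}\label{appKP}

We use the theorem of Koteck\'y and Preiss \cite{KP} in the following form. Consider a finite set of polymers $\cc$, with complex weights $w(\cc)$ and a reflexive symmetric relation of incompatibility, written $\nsim$. Let $\mathcal{Z}$ be the sum of $\prod w(\cc)$ over the families of pairwise compatible polymers. Suppose that functions $\alpha,\beta\geq0$ satisfy
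\[
\sum_{\cc'\nsim\cc}|w(\cc')|\,\ee^{\alpha(\cc')+\beta(\cc')}\leq\alpha(\cc)\qquad\text{for all }\cc .
\]
Then $\mathcal{Z}=\exp\sum_\CC\phi(\CC)$. The sum runs over the clusters, that is, the sets of polymers connected for $\nsim$. The term $\phi(\CC)$ is a holomorphic function of the weights of the polymers in $\CC$ alone, and
\[
\sum_{\CC\nsim\cc}|\phi(\CC)|\exp\sum_{\cc'\in\CC}\beta(\cc')\leq\alpha(\cc).
\]

\begin{proof}[Proof of Proposition \ref{cluster}]
\emph{Contours.} Spin configurations correspond bijectively to labellings $(n_e)$ whose signed sum around each cell vanishes, the frozen vertices being identified. Call two edges adjacent if they border a common cell. A contour $\cc$ is such a labelling with nonempty connected support. We denote by $|\cc|$ its number of edges and by $\sigma^\cc$ its spin configuration. Two contours are compatible if they touch no common cell.

Every configuration is uniquely a sum of pairwise compatible contours. Its weight in \eqref{Zladder} is the product of their weights $w(\cc)$, in which we include the factor $\omega^{-j\sigma^\cc(o)}$.

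\emph{The basic estimate.} Fix $\kappa>0$ with $\theta_1=\theta\ee^{2\kappa}<1$. We claim that, for small $\varepsilon$ and every cell $f$,
\begin{equation}\label{Peierls}
\sum_{\cc\text{ touching }f}|w(\cc)|\,\ee^{2\kappa|\cc|}\leq\kappa/2 .
\end{equation}
A contour is determined by its labels on the vertical edges, so it has $m\geq1$ such edges. It touches at most $2m$ gaps. If it has $m'$ horizontal edges, conditions (a)--(c) give
\[
|w(\cc)|\,\ee^{2\kappa|\cc|}\leq\big(\varepsilon\,\ee^{2\kappa}B^6\theta^{-4}\big)^m\,\theta_1^{m'} .
\]

Regard the support of $\cc$ as a connected graph on the cells, in which each edge of the first column leads to an extra vertex of its own. There is a closed walk from $f$ that crosses each edge exactly twice. For each of its $2m$ crossings of vertical edges, record three data: the net number $\nu\in\mathbb{Z}$ of cells climbed since the previous such crossing or since the start, the edge crossed, and its label. For given $\nu$ there are at most $6N$ choices of the last two. The record determines $\cc$, and $\sum|\nu|\leq2m'$. So the left hand side of \eqref{Peierls} is at most
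\[
\sum_{m\geq1}\Big(\varepsilon\,\ee^{2\kappa}B^6\theta^{-4}\Big)^m\Big(6N\sum_{\nu\in\mathbb{Z}}\theta_1^{|\nu|/2}\Big)^{2m},
\]
which tends to $0$ with $\varepsilon$. This proves \eqref{Peierls}.

A contour touches at most $2|\cc|$ cells. Hence the theorem applies with $\alpha(\cc)=\beta(\cc)=\kappa|\cc|$. It still applies if we add, for each cell, a polymer of weight zero that occupies this cell and has $\alpha=\kappa/2$. We conclude that $\mathcal{Z}\neq0$ and
\begin{equation}\label{KPbound}
\sum_{\CC\text{ touching }f}|\phi(\CC)|\,\ee^{\kappa|\CC|}\leq\kappa/2,\qquad |\CC|=\sum_{\cc\in\CC}|\cc| .
\end{equation}

\emph{Locality.} We build a path from $o$ to a frozen vertex. At a vertex of the $i$-th column that is not frozen, let $f_i$ be the cell of the $i$-th gap bordered by the edge just below it. Go down along $f_i$. If $f_i$ is the bottom cell, the path ends at a frozen vertex. Otherwise it follows the lower horizontal edge of $f_i$ to the next column.

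Let $\cc$ have different weights in $\mathcal{Z}$ and $\mathcal{Z}'$. Then either it contains the edge just below $o$, or $\sigma^\cc(o)\neq0$. In both cases it contains an edge of the first column and an edge of the path. So it touches some $f_i$. Being connected, it then has an edge in each of the columns $1,\dots,i$, and $|\cc|\geq i$.

Put $\ell=\sum_\CC(\phi'(\CC)-\phi(\CC))$. Only clusters containing such a contour contribute. By \eqref{KPbound},
\[
|\ell|\leq\kappa\sum_{i\geq1}\ee^{-\kappa i}<1 ,
\]
which proves \textsf{I)}. In the same way, the clusters with $|\CC|>n$ contribute at most $(\kappa n+1)\ee^{-\kappa n}$. The remaining ones touch a cell $f_i$ with $i\leq n$, so they lie within distance $2n$ of $o$. This proves \textsf{II)}.
\end{proof}

\subsection{Reduction to the Ising model}

For $N=2$, write $W(1)=\ee^{-2K_\perp}$ and $\Wb(1)=\ee^{-2K_\parallel}$. From \eqref{weights},
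\[
\ee^{-2K_\perp}=\tan(\pi/4-u),\qquad \ee^{-4K_\parallel}=\tan(u+v)\tan(u-v).
\]
Hence $\cosh2K_\perp=1/\cos2u$ and $\coth2K_\parallel=\cos2v/\cos2u$. Theorem \ref{main} becomes
\[
\M=\frac{\sin v}{\sin u}=\left(\frac{\cosh2K_\perp-\coth2K_\parallel}{\cosh2K_\perp-1}\right)^{1/2},
\]
which is the formula of McCoy and Wu \cite{MW}.

\subsection{Comparison with the low temperature expansion for $N=3$}

The new factor in \eqref{formula} is already visible at the first order. Take $N=3$ and $u=\pi/12$, so that $W(1)=W(2)=\theta=(\sqrt3-1)/2$ and $\theta/(1-\theta)=1/\sqrt3$. To leading order,
\[
\Wb(1)=\gamma/\sqrt3,\qquad\Wb(2)=2\gamma^2/3,\qquad\gamma^3=3(u-v).
\]
At order $\gamma^3$ only the first column is excited, through one of the sequences of values $0,1,0$ or $0,2,0$ or $0,1,2,0$. Summing over the lengths, the parts of these excitations that reach the value $n$ at $o$ have total weight $\gamma^n\psi_n$, where
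\[
\psi_1=\frac{1}{\sqrt3}\cdot\frac1{\sqrt3}=\frac13,\qquad
\psi_2=\Big(\frac23+\frac{\psi_1}{\sqrt3}\Big)\frac1{\sqrt3}=\frac{1+2\sqrt3}{9}.
\]
Each nonzero value of the boundary spin thus has probability $\gamma^3\psi_1\psi_2/\theta$ to leading order, and
\[
1-\M\sim3\gamma^3\psi_1\psi_2/\theta\sim\big(\tfrac73+\sqrt3\big)(u-v).
\]
Formula \eqref{formula} gives the coefficient $\cot u+\frac13\cot3u=(2+\sqrt3)+\frac13$, in agreement. The term $\frac13$ is the contribution of $k^{1/9}$.

\end{document}
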